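\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nrd}{\operatorname{Nrd}}

\title{Large simple Hecke submodules: a power of the level in odd weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d_{k,N}(\chi)$ be the largest degree of the Hecke field of a newform in $S_k(\Gamma_0(N),\chi)$. Bettin, Perret-Gentil and Radziwi\l\l{} bounded it from below by a quantity of order at most $\log\log N$. For odd $k\ge3$ we prove that $d_{k,N}(\chi)\ge N^{c/k}$, with $c>0$ absolute, for every large level and every nebentypus of conductor at most $N^{c/k}$ for which newforms exist. We also give a power-saving bound for the number of newforms of small degree. For even $k\ge4$ and trivial nebentypus, we show that asymptotically at least a third of the newforms have degree at least $(\log N)^{1-\eps}$, for prime $N$ and for almost all $N$.
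\end{abstract}

\maketitle

\section{Introduction}

Let $k\ge2$ and $N\ge2$ be integers, and let $\chi$ be a character modulo $N$, of conductor $q_\chi$, with $\chi(-1)=(-1)^k$. We write $B_k(N,\chi)$ for the set of normalized newforms $f=\sum a_f(n)e(nz)$ in $S_k(\Gamma_0(N),\chi)$, and put
\[K_f=\Q(a_f(n):(n,N)=1),\qquad d_{k,N}(\chi)=\max_{f\in B_k(N,\chi)}\deg K_f.\]
The trivial character is omitted from the notation. The Galois orbit of $f$ corresponds to a simple rational Hecke module of dimension $\deg K_f$, so $d_{k,N}(\chi)$ measures the largest such module. Tsaknias' generalization \cite{Tsa} of Maeda's conjecture leads one to expect that $d_{k,N}\gg_{k,\eps}N^{1-\eps}$ for square-free $N$, and it is natural to expect the same with a nebentypus.

Much less has been proved. Along levels co-prime to a fixed prime, Serre \cite{Ser97} showed that $d_{k,N}\to\infty$, and Royer \cite{Roy} and Murty--Sinha \cite{MS} obtained the rate $\sqrt{\log\log N}$ (see \cite{KMRX} for Atkin--Lehner subspaces). Lipnowski and Schaeffer \cite{LS} reached $\log\log N$ for $k=2$ and prime $N\equiv7\pmod 8$. Bettin, Perret-Gentil and Radziwi\l\l{} \cite[Theorems 1 and 2]{BPR} then proved, in even and odd weight, that
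\begin{equation}\label{eq:BPR}
d_{k,N}(\chi)\gg_k\frac{\log\log N}{\log(2p_N)},
\end{equation}
where $p_N$ is the least prime not dividing $N$. Eisenstein congruences give $d_{k,N}\gg_k\log N$ on a set of primes of lower density at least $3/4$ \cite{BM}; see also \cite{KKMS}. For odd $k$ and square-free $N$, \cite[Theorem 3]{BPR} gives a further bound, which for fixed $\chi$ is of order $2^{\omega(N)}=N^{o(1)}$.

Our main result replaces \eqref{eq:BPR} by a power of $N$ in odd weight, with no condition on the factorization of $N$.

\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ with the following property. Let $k\ge3$ be odd, let $N$ be sufficiently large in terms of $k$, and suppose that $q_\chi\le N^{c/k}$. If $B_k(N,\chi)$ is not empty, then
\[d_{k,N}(\chi)\ge N^{c/k}.\]
\end{theorem}

We deduce this from a statement about almost all newforms. Throughout the paper we factor
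\[N=N_1N_2,\qquad N_2=\prod_{\ell\,\|\,N,\ \ell\nmid q_\chi}\ell,\]
where $\ell$ runs over primes. For square-free $N$ we have $N_1=q_\chi$.

\begin{theorem}\label{thm2}
Let $k\ge3$ be odd. With an absolute constant $C$, the following hold.
\begin{enumerate}
\item[(a)] For all $D\ge1$ and $\eps>0$,
\[\#\{f\in B_k(N,\chi):\deg K_f\le D\}\ll_{k,N_1,\eps}N^\eps D^{14k}.\]
\item[(b)] Uniformly in $N$ and $\chi$, all but $O_k(N^{1/3})$ forms $f\in B_k(N,\chi)$ satisfy
\[\deg K_f>\frac{N_2^{1/(Ck)}}{N_1\log N}.\]
\item[(c)] If no Dirichlet $L$-function vanishes in $\Re s>7/8$, then the factor $N_1$ can be omitted from \textup{(b)}.
\end{enumerate}
\end{theorem}

When it is not empty, $B_k(N,\chi)$ has $N^{1+o(1)}$ elements. So for fixed $\chi$ and square-free $N$, almost all newforms have degree at least $N^{1/(14k)-\eps}$, and only $O(N^\eps)$ of them have bounded degree. The proportion of forms of bounded degree was known to tend to zero (see \cite{Ser97,Bin,Ross25} for the various settings), and Serre asked for a power saving. In weight $2$ and prime level, Sarnak and Zubrilina \cite{SZ} save a factor $\exp((\log N)^\beta)$, with $\beta<1$ depending on the degree. Part (a) gives the saving $N^{1-\eps}$ in odd weight.

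\begin{remark}
The hypothesis in (c) is part of the main theorem of the recent preprint \cite{OAI}. Granting it, almost all newforms have degree at least a power of $N$ whenever $N$ is square-free and $q_\chi\le N^{1-\delta}$. Our other results do not depend on it.
\end{remark}

In even weight we obtain a weaker bound, which still holds for a positive proportion of the newforms.

\begin{theorem}\label{thm3}
There is an absolute constant $c>0$ with the following property. Let $k\ge4$ be even, let $P$ be the largest prime factor of $N$, and let $N_1$ be the powerful part of $N$. As $N\to\infty$, a proportion at least $\frac{k-2}{2k-2}-o(1)$ of the forms $f\in B_k(N)$ satisfy
\[\deg K_f>\frac{c\log P}{k\log(N_1\log N)}.\]
\end{theorem}

The right-hand side is $\gg_k\log N/\log\log N$ for every prime level. It exceeds $(\log N)^{1-\eps}$ for almost all $N$, because almost all integers have $N_1\le\log N$ and $\log P\ge(\log N)^{1-\eps/2}$. For comparison, \eqref{eq:BPR} and the results of \cite{BM,KKMS} each produce a single Galois orbit.

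\subsubsection*{Outline of the proofs}
As in \cite{BPR}, the arithmetic input is that a non-zero algebraic integer cannot have all its conjugates small. We apply this to traces and determinants formed from the eigenvalues at many primes.

In odd weight, $K_f$ contains $\sqrt{N_2}$ up to a root of unity. This fact is used by Choie--Kohnen \cite{CK} and in \cite[Theorem 3]{BPR}, where independent square roots are counted. We use instead the size of the ramified primes. The trace of $\sqrt{N_2}\,a_f(p)$ is essentially divisible by $N_2$, so it vanishes when $p$ and $\deg K_f$ are below a small power of $N_2$. This is a linear relation among the conjugates of $f$ that holds at all small primes (Proposition \ref{prop:relation}).

We then show that very few newforms take part in a short relation (Proposition \ref{prop:sieve}). For this we use Linnik's large sieve argument, in the automorphic form due to Duke and Kowalski \cite{DK}, applied to Ramakrishnan's lifts \cite{Ram} of pairs of newforms to $\GL_4$. Related estimates for Rankin--Selberg $L$-functions are in \cite{BTZ}. General levels are reached by twisting and by a version of Brumer's theorem \cite{Bru} on cyclotomic subfields of $K_f$.

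In even weight, ramification is replaced by congruences modulo $P$ between newforms. These are the congruences between opposite Atkin--Lehner signs studied in \cite{CS,AGM}. We derive what we need from the quaternionic description of modular forms, in the spirit of \cite{Ser96}.

\subsubsection*{Limitations of the method}
We do not reach the expected exponent $1-\eps$. Our relation holds for $p\le X$ only when $(\deg K_f)^2X^{k-1}\ll N$, and more than $X$ forms always satisfy some relation at these primes. So for fixed $\chi$ the argument cannot go beyond $N^{1/(k+1)}$.

We also do not obtain a power of $N$ in even weight. There the two congruent forms need not be conjugate, and our determinant is known to be divisible by only one factor $P$. Finally, we do not improve \eqref{eq:BPR} in weight $2$, for primitive nebentypus, or in even weight when all prime factors of $N$ are very small.

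\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}

Write $B=B_k(N,\chi)$ and $\lambda_f(n)=a_f(n)n^{-(k-1)/2}$. The $a_f(n)$ are algebraic integers, and $|\lambda_f(p)|\le2$ for primes $p$ by Deligne's theorem. The Galois conjugates of $f$ are newforms of level $N$ with the conjugate nebentypus. By strong multiplicity one, $K_f$ is generated by the $a_f(p)$ with $p$ outside any given finite set, and it contains all the $a_f(n)$ and the values of $\chi$.

Let $\beta=\mu*\mu$. The dimension formulas recalled in \cite[Sections 2 and 3]{Ross24} give
\begin{equation}\label{eq:dim}
|B|=\frac{k-1}{12}\,\nu+O_\eps(N^{1/2+\eps}),\qquad
\nu=\sum_{q_\chi\mid M\mid N}\beta(N/M)\,M\prod_{\ell\mid M}\Big(1+\frac1\ell\Big).
\end{equation}
If $2\mid q_\chi$ and $2\,\|\,N/q_\chi$, then $B$ is empty \cite[Theorem 1.2]{Ross24}. Otherwise $\nu/N$ is a product over $\ell\mid N$ of factors of the form
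\[1\pm\tfrac1\ell,\qquad1-\tfrac1\ell-\tfrac1{\ell^2},\qquad(1+\tfrac1\ell)(1-\tfrac1\ell)^2,\qquad(1+\tfrac1\ell)(1-\tfrac2\ell)\ \text{ with }\ell>2.\]
Each is at least $1/4$, so $\nu=N^{1+o(1)}$ and $|B|=N^{1+o(1)}$ for fixed $k$.

We begin with the linear relation.

\begin{proposition}\label{prop:relation}
Let $k\ge3$ be odd, let $f\in B$, and let $S\subset B$ be the set of conjugates of $f$ over $\Q(\chi)$. There are non-zero complex numbers $(c_g)_{g\in S}$, all of the same modulus, such that
\[\sum_{g\in S}c_g\,a_g(p)=0\]
for every prime $p$ with $8(\deg K_f)^2p^{k-1}<N_2$.
\end{proposition}

\begin{proof}
Let $r$ be the order of $\chi$, let $L=\Q(\chi)=\Q(\zeta_r)$, and put $M=N_2/(N_2,r)$. Let $\chi^*$ be the primitive character inducing $\chi$. For $\ell\mid N_2$ we have $a_f(\ell)^2=\chi^*(\ell)\ell^{k-2}$ by \cite[Theorem 3]{Li}. Since $k$ is odd,
\[\xi=a_f(M)/M^{(k-3)/2}\]
lies in $K_f$, and $\xi^2=\chi^*(M)M$. So every conjugate of $\xi$ is $\sqrt M$ times a root of unity. For each embedding $\sigma$ of $K_f$ over $L$, put $c_{f^\sigma}=\sigma(\xi)$. The sum in the statement is then
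\[t=\Tr_{K_f/L}(\xi a_f(p))\in L.\]

The number $t/\sqrt M$ is an algebraic integer, so $t$ lies in every prime of $L$ dividing $M$. As $M$ is square-free and its prime factors are unramified in $L$, it follows that $t/M$ is an algebraic integer. All conjugates of $t/M$ have modulus at most $2[K_f:L]p^{(k-1)/2}/\sqrt M$. If $t\ne0$, this forces $M\le4[K_f:L]^2p^{k-1}$. Using $r\le2\varphi(r)^2$, we get
\[N_2\le rM\le8(\deg K_f)^2p^{k-1}.\qedhere\]
\end{proof}

In the next four statements $k\ge2$ may have either parity. Let $X,V\ge1$. We call a non-empty set $\Pc$ of primes \emph{$(X,V)$-admissible} if its elements satisfy $2^{10}<p\le X$ and $p\nmid N$, and if
\[\Big|\sum_{p\in\Pc}\psi(p)\Big|\le\frac{|\Pc|}{2V}\]
for every non-principal real character $\psi$ modulo $8N_1$. For such a set, put
\[\langle f,g\rangle=\frac1{|\Pc|}\sum_{p\in\Pc}\lambda_f(p)\overline{\lambda_g(p)}.\]
We call $f\in B$ \emph{exceptional} if $|\langle f,g\rangle-\delta_{f=g}|\ge1/V$ for some $g\in B$.

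\begin{lemma}\label{lem:dependent}
Let $S\subset B$ with $|S|\le V$. Suppose that $\sum_{g\in S}c_ga_g(p)=0$ for all $p\in\Pc$, with the $c_g$ not all zero. Then every $f\in S$ for which $|c_f|$ is maximal is exceptional.
\end{lemma}

\begin{proof}
We have $\sum_{g\in S}\overline{c_g}\langle f,g\rangle=0$, and hence
\[|c_f|\le|c_f|\sum_{g\in S}|\langle f,g\rangle-\delta_{f=g}|.\]
Some term of the last sum is at least $1/|S|\ge1/V$.
\end{proof}

\begin{lemma}\label{lem:primes}
There is an absolute constant $C_0$ such that, for $N$ large and $X\ge(N_1\log N)^{C_0}$, there is a set $\Pc$ that is $(X,V)$-admissible for every $V$ and has $|\Pc|\gg X/(N_1^2\log X)$.
\end{lemma}

\begin{proof}
Put $q=8N_1$. If $C_0$ is large enough and $X\ge q^{C_0}$, each reduced class modulo $q$ contains $\gg X/(q^2\log X)$ primes up to $X$. This follows from the quantitative form of Linnik's theorem \cite[Corollary 18.8]{IK}, and for bounded $q$ from the prime number theorem in progressions. The bound persists after discarding the $O(\log N)$ primes that divide $N$ or are below $2^{10}$. Now take the same number of primes from each class. All non-principal character sums over the resulting set vanish.
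\end{proof}

\begin{proposition}\label{prop:sieve}
Suppose that $N_2>1$ and that $\Pc$ is $(X,V)$-admissible. Let $m\ge1$ be an integer, let $0<\eps<1/4$, and put
\[Y=X^m,\qquad Z=\Big(\frac{4mV^2X}{|\Pc|}\Big)^m,\qquad Q=N_1^{32}N_2^{10}.\]
If
\begin{equation}\label{eq:condition}
ZQ^{1/4}\le Y^{1/2}(NY)^{-2\eps},
\end{equation}
then the number of exceptional forms is $\ll_{k,\eps}(NY)^{2\eps}Z$.
\end{proposition}

\begin{proof}
Since $Z\ge1$, we may assume that $N$ is large in terms of $k$ and $\eps$.

\emph{Step 1: a cuspidal representation for each pair.}
Let $\pi_f$ be the unitary cuspidal representation attached to $f\in B$. It is tempered at every place. At $\ell\mid N_2$ it is an unramified twist of the Steinberg representation, so $\pi_f$ is not dihedral. Let $f,g\in B$.

Suppose first that $\pi_g\cong\pi_f\otimes\psi$ for a character $\psi$. Comparing central characters gives $\psi^2=1$. Comparing conductors shows that $\psi$ is unramified at the primes not dividing $N_1$. So $\psi$ is a real character modulo $8N_1$, and it is principal exactly when $f=g$. We put $\Pi_{f,g}=\Ad\pi_f\otimes\psi$, which is cuspidal on $\GL_3$ by \cite{GJ}. For $p\nmid N$,
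\[\lambda_f(p)\overline{\lambda_g(p)}=\psi(p)+\lambda_{\Pi_{f,g}}(p).\]

Otherwise we put $\Pi_{f,g}=\pi_f\boxtimes\widetilde\pi_g$. By \cite[Theorem M]{Ram}, the tensor product of two non-dihedral cuspidal representations of $\GL_2$ that are not twists of each other is cuspidal on $\GL_4$. In this case $\lambda_f(p)\overline{\lambda_g(p)}=\lambda_{\Pi_{f,g}}(p)$ for $p\nmid N$.

By admissibility, for each exceptional $f$ there is a $g$ such that $\Pi=\Pi_{f,g}$ satisfies
\begin{equation}\label{eq:large}
\Big|\sum_{p\in\Pc}\lambda_\Pi(p)\Big|\ge\frac{|\Pc|}{2V}.
\end{equation}
Let $\Pi_1,\dots,\Pi_R$ be the distinct representations of the form $\Pi_{f,g}$ that satisfy \eqref{eq:large}.

Each $\Pi_i$ arises from $O(2^{\omega(N)})$ forms $f$. Indeed, on $\GL_3$ its central character is $\psi$, so it determines $\Ad\pi_f$. On $\GL_4$, the exterior squares of its Satake parameters are the parameters of $\Ad\pi_f\boxplus\Ad\pi_g$. The uniqueness of isobaric decompositions \cite[Theorem 4.4]{JS} then leaves at most two choices for $\Ad\pi_f$. Finally, $\Ad\pi_f$ determines $\pi_f$ up to twist \cite[Theorem 4.1.2]{Ram}, and there are $O(2^{\omega(N)})$ real characters modulo $8N_1$. It therefore suffices to prove that $R\ll(NY)^\eps Z$.

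\emph{Step 2: correlations.}
Let $i\ne j$. The central characters of $\Pi_i$ and $\Pi_j$ have finite order, so these representations do not differ by a power of $|\det|$. By Rankin--Selberg theory (see \cite{Cog}), $L(s,\Pi_i\times\widetilde\Pi_j)$ is entire of finite order and has the usual functional equation.

Its conductor is at most $Q$. Indeed, both lifts in Step 1 are compatible with the local Langlands correspondence \cite{GJ,Ram}. So each local parameter of $\Pi_i\times\widetilde\Pi_j$ is a direct summand of a tensor product of four parameters of forms in $B$ or their duals. At $\ell\mid N_2$, inertia acts trivially on this $16$-dimensional product and the monodromy operator has $\binom42=6$ Jordan blocks, so the conductor exponent is at most $10$. At $\ell\mid N_1$, two applications of the inequality $a(\rho\otimes\rho')\le a(\rho)\dim\rho'+a(\rho')\dim\rho$ for conductor exponents \cite{BH} give the bound $32v_\ell(N)$.

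All local components are tempered, and there are finitely many possible gamma factors for given $k$. The Phragm\'en--Lindel\"of principle in $-\eps\le\Re s\le1+\eps$ thus gives
\begin{equation}\label{eq:convexity}
L(\tfrac12+\eps+it,\Pi_i\times\widetilde\Pi_j)\ll_{k,\eps}Q^{1/4}(1+|t|)^4.
\end{equation}

Define a completely multiplicative function $x_i$ by $x_i(p)=\lambda_{\Pi_i}(p)$ if $p>2^{10}$ and $p\nmid N$, and $x_i(p)=0$ otherwise. Then $|x_i(p)|\le4$, so $|x_i(p)x_j(p)p^{-s}|\le1/2$ for $\Re s\ge1/2$. Comparing Euler products,
\[\sum_{n\ge1}\frac{x_i(n)\overline{x_j(n)}}{n^s}=L(s,\Pi_i\times\widetilde\Pi_j)H(s).\]
In $\Re s\ge1/2$, the factor of $H$ at $p$ is at most $2^{16}$ in modulus if $p\mid N$ or $p\le2^{10}$, and it is $1+O(p^{-2\Re s})$ otherwise. So $H$ is holomorphic and $\ll_\eps N^\eps$ in $\Re s\ge1/2+\eps$. We integrate against $\Gamma(s)Y^s$ and move the contour to $\Re s=1/2+\eps$. By \eqref{eq:convexity},
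\[G_{ij}:=\sum_{n\ge1}x_i(n)\overline{x_j(n)}e^{-n/Y}\ll_{k,\eps}(NY)^\eps Y^{1/2}Q^{1/4}\qquad(i\ne j).\]
On the diagonal, the bound $e^{-n/Y}\ll(Y/n)^{1+\eps}$ gives
\[G_{ii}\ll Y^{1+\eps}\prod_{p>2^{10}}(1-16p^{-1-\eps})^{-1}\ll_\eps Y^{1+\eps}.\]

\emph{Step 3: large values.}
Let $b_n$ be the number of ordered $m$-tuples from $\Pc$ with product $n$. Then $b_n=0$ for $n>Y$, and
\[\sum_nb_n^2\le m!\,|\Pc|^m,\qquad\sum_nb_nx_i(n)=\Big(\sum_{p\in\Pc}\lambda_{\Pi_i}(p)\Big)^m.\]
The Gram matrix of the vectors $(x_i(n)e^{-n/2Y})_n$ is $(G_{ij})$, whose operator norm is at most $\max_i\sum_j|G_{ij}|$. Pairing these vectors with $(b_ne^{n/2Y})_n$ and using \eqref{eq:large}, we obtain
\[R\Big(\frac{|\Pc|}{2V}\Big)^{2m}\le\sum_{i\le R}\Big|\sum_nb_nx_i(n)\Big|^2\ll_{k,\eps}m^m|\Pc|^m(NY)^\eps\big(Y+RY^{1/2}Q^{1/4}\big).\]
By \eqref{eq:condition}, this gives $R\ll_{k,\eps}(NY)^\eps Z+(NY)^{-\eps}R$. For large $N$ the last term can be absorbed into the left-hand side.
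\end{proof}

The implied constant above does not depend on $m$. This allows $X$ to be as small as a power of $\log N$.

\begin{lemma}\label{lem:short}
Let $C=\max(C_0,300)$. Suppose that $N$ is large, $N_2>1$, $V\ge1$ and
\[X:=(N_1V\log N)^C\le N.\]
Then there is an $(X,V)$-admissible set for which only $O_k(N^{1/3})$ forms are exceptional. Under the hypothesis of Theorem \ref{thm2}(c), the same holds with $N_1$ omitted from the definition of $X$.
\end{lemma}

\begin{proof}
Write $X=W^C$. In the first case, take $\Pc$ from Lemma \ref{lem:primes}. In the second case, take all primes $p\nmid N$ in $(2^{10},X]$, so that $|\Pc|\gg X/\log X$. For non-principal $\psi$ modulo $8N_1$, the explicit formula gives $\sum_{p\in\Pc}\psi(p)\ll X^{7/8}(\log N)^2$. Since $V(\log N)^3\le W^3\le X^{1/100}$, this set is admissible.

In both cases $V^2X/|\Pc|\ll W^2/\log N$. Let $m$ be the least integer with $Y=X^m\ge N^{18}$. Then $Y\le N^{19}$ and $m\le19\log N$. For large $N$ we get
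\[4mV^2X/|\Pc|\le W^3\le X^{1/100},\]
so $Z\le N^{0.19}$. Also $Q^{1/4}\le N^8$, and $(NY)^{2\eps}\le N^{0.1}$ for $\eps=1/400$. Hence \eqref{eq:condition} holds, and Proposition \ref{prop:sieve} leaves $O_k(N^{0.29})$ exceptional forms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Proposition \ref{prop:relation} and Lemma \ref{lem:dependent} show that, for any $(X,V)$-admissible set,
\begin{equation}\label{eq:key}
\text{if $8V^2X^{k-1}<N_2$, then every $f\in B$ with $\deg K_f\le V$ is exceptional.}
\end{equation}

For (a), we may assume that $N$ is large in terms of $k$, $N_1$ and $\eps$. By \eqref{eq:dim} we may also assume that $D^{14k}\le N$. Take
\[V=D,\qquad X=\Big(\frac{N_2}{9D^2}\Big)^{1/(k-1)},\qquad m=7k.\]
Then $X^{k-1}\gg N^{1-1/(7k)}$, and Lemma \ref{lem:primes} supplies an admissible set with $|\Pc|\gg X/\log X$. It follows that
\[N^{7+6/(k-1)}\ll Y\le N^{11},\qquad Z\ll D^{14k}(\log N)^{7k},\qquad ZQ^{1/4}\ll N^{7/2}(\log N)^{7k}.\]
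So \eqref{eq:condition} holds for all sufficiently small $\eps$. Proposition \ref{prop:sieve} and \eqref{eq:key} give (a).

For (b), we may assume that $N$ is large and that $V:=N_2^{1/(Ck)}/(N_1\log N)$ is at least $1$. Lemma \ref{lem:short} applies with $X=N_2^{1/k}$. Since $8V^2<X$, we conclude by \eqref{eq:key}. Part (c) follows in the same way with $V=N_2^{1/(Ck)}/\log N$.
\end{proof}

To treat all levels we need to control the primes whose cube divides $N$. The following is a crude version of a result of Brumer \cite[Theorem 5.5]{Bru}. We include a proof that allows any weight and nebentypus.

\begin{lemma}\label{lem:cube}
Let $N_3$ be the product of the prime powers $\ell^a\,\|\,N$ with $a\ge3$. Then $\deg K_f\gg N_3^{1/5}$ for every $f\in B$.
\end{lemma}

\begin{proof}
Fix such an $\ell^a$ and a prime $\lambda\nmid\ell$ of $K_f$. Let $\rho$ be the restriction of the $\lambda$-adic representation of $f$ to the absolute Galois group $G$ of $\Q_\ell$. By local-global compatibility \cite{Car}, $\rho$ has conductor exponent $a$, and the characteristic polynomials of elements of inertia have coefficients in $K_f$. Let $b$ be the largest break of $\rho$ in the upper numbering. Then $a\le2+2b$, so $b\ge a/2-1>0$, and $\rho(G^b)\ne1$.

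There is a Galois extension $E/\Q_\ell$ over which the semisimplification of $\rho$ is a sum of two characters, with $[E:\Q_\ell]\le2$ for odd $\ell$ and $[E:\Q_2]\le24$ (see \cite{Weil}). Let $e$ be its ramification index and $U^i$ its higher unit groups. We view the two characters as characters of $E^\times$. They have finite $\ell$-power order on $U^1$.

Suppose that $\ell\ge5$. Then $E$ is tame, so $G^b=G_E^{eb}$, and one of the characters is non-trivial on $U^{\lceil eb\rceil}$. As $e<\ell-1$, we have $U^{i+e}=(U^i)^\ell$ for $i\ge1$. Put $s=\lceil b\rceil$. Since $\lceil eb\rceil>e(s-1)$, every element of $U^{\lceil eb\rceil}$ is an $\ell^{s-1}$-th power in $U^1$. So our character takes a value of order $\ell^s$ on $U^1$, and $s\ge\lceil a/2\rceil-1\ge a/4$.

For $\ell\in\{2,3\}$ there are finitely many possible $E$. We have $G^b=G_E^{eb-O(1)}$ for large $b$, and $U^{i+e}=(U^i)^\ell$ for $i>e$. The same argument gives a value of order $\ell^s$ with $s\ge a/4-O(1)$, where we take $s=0$ if $b$ is bounded.

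In all cases a primitive $\ell^s$-th root of unity is an eigenvalue of an element of inertia, so it has degree at most $2$ over $K_f$. With $n=\prod_\ell\ell^s\gg N_3^{1/4}$, we conclude that $\deg K_f\ge2^{-\omega(n)}\varphi(n)\gg N_3^{1/5}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Put $\eta=1/(20Ck)$ and $c=1/(120C)$, so that $c/k=\eta/6$. If $N_3>N^\eta$, the result follows from Lemma \ref{lem:cube}. We may therefore assume that $N_3\le N^\eta$.

Let $M$ be the product of the odd primes $\ell\nmid q_\chi$ with $\ell^2\,\|\,N$, and put $N'=N/M\ge N^{1/2}$. We regard $\chi$ as a character modulo $N'$ and factor $N'=N_1'N_2'$ as before. Then $M\mid N_2'$ and $N_1'\mid4N_3q_\chi^2$. Hence, for large $N$,
\[N_1'\le4N^{3\eta},\qquad N_2'\ge N^{1/4}.\]
As $B$ is not empty and $M$ is odd, we are not in the case where $2\mid q_\chi$ and $2\,\|\,N'/q_\chi$. So $|B_k(N',\chi)|=(N')^{1+o(1)}$, and Theorem \ref{thm2}(b) provides $g\in B_k(N',\chi)$ with
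\[\deg K_g>\frac{N^{5\eta}}{4N^{3\eta}\log N}\ge N^\eta.\]

Let $f$ be the newform obtained by twisting $g$ by the Jacobi symbol modulo $M$. At $\ell\mid M$, the twist of the Steinberg representation by a tamely ramified character has conductor $\ell^2$. The other local conductors and the central character do not change. Thus $f\in B_k(N,\chi)$. Since $a_f(p)=\pm a_g(p)$ for $p\nmid N$, we have $K_f=K_g$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

In this section $k\ge4$ is even and $\chi$ is trivial, so $N_1$ is the powerful part of $N$. We first show that most newforms come in congruent pairs.

\begin{lemma}\label{lem:pairs}
Let $\ell\ge5$ be a prime with $\ell\,\|\,N$, and let $\mathfrak l$ be a prime of $\overline\Z$ above $\ell$. After removing at most $|B_2(N)|+1$ forms, $B_k(N)$ can be partitioned into two-element sets $\{f,g\}$ such that
\[a_f(p)\equiv a_g(p)\pmod{\mathfrak l}\qquad\text{for all }p\nmid N.\]
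\end{lemma}

\begin{proof}
We work in the free abelian group on the systems of eigenvalues $(t_p)_{p\nmid N}$ with $t_p\in\overline\F_\ell$. A finite-dimensional Hecke module $W$ over $\overline\F_\ell$ has a class $[W]$ in this group, in which each system is counted with the dimension of its generalized eigenspace. A set of newforms also has a class, the sum of the reductions of its elements modulo $\mathfrak l$. We must show that at most $|B_2(N)|+1$ coefficients of $[B_k(N)]$ are odd.

Let $H$ be the quaternion algebra over $\Q$ ramified at $\ell$ and $\infty$. For $M\mid N/\ell$, let $R\subset H$ be an Eichler order of level $M$. For a $\Z_\ell[R_\ell^\times]$-module $W$, put
\[\Ac_M(W)=\{\phi:H^\times\backslash\widehat H^\times\to W\ :\ \phi(xu)=u_\ell^{-1}\phi(x)\text{ for all }u\in\widehat R^\times\},\]
with its usual operators $T_p$ for $p\nmid N$. This is a finite direct sum of invariants of $W$ under groups of order dividing $24$. Since $\ell\ge5$, the functor $\Ac_M$ is exact.

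We identify $R_\ell$ with the ring of matrices $u=\left(\begin{smallmatrix}x&y\\ \ell y'&x'\end{smallmatrix}\right)$, where $x,y$ are integers of the unramified quadratic extension of $\Q_\ell$ and the prime denotes conjugation. So $R_\ell^\times$ acts on $W_w=\Sym^{w-2}(\overline\F_\ell^{\,2})$ for even $w\ge2$, and this action lifts to characteristic zero. There, the Jacquet--Langlands correspondence \cite{JL} identifies the quaternionic forms with the $\ell$-new cusp forms of weight $w$ and level $\ell M$, apart from the constant functions when $w=2$. By exactness,
\[[\Ac_M(W_w)]=\sum_{M'\mid M}\tau(M/M')\,[B_w(\ell M')]+\delta_{w=2}\,\mathcal E,\]
where $\tau$ is the divisor function and $\mathcal E$ is the system $(1+p)_p$. Inverting,
\begin{equation}\label{eq:JL}
\sum_{M\mid N/\ell}\beta\Big(\frac N{\ell M}\Big)[\Ac_M(W_w)]=[B_w(N)]+\delta_{w=2}\,\mu(N/\ell)\,\mathcal E.
\end{equation}

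The composition factors of $W_k$ are the characters
\[\theta_{a,b}:u\mapsto x^a(x')^b\bmod\ell,\qquad a,b\ge0,\quad a+b=k-2.\]
A uniformizer of $R_\ell$ normalizes $R_\ell^\times$ and exchanges $x$ and $x'$ modulo $\ell$. Right translation by it is therefore an isomorphism of Hecke modules $\Ac_M(\theta_{a,b})\cong\Ac_M(\theta_{b,a})$. With $j=(k-2)/2$, we deduce that
\[[\Ac_M(W_k)]\equiv[\Ac_M(\theta_{j,j})]\pmod2.\]

Now $\theta_{j,j}$ is the reduction of $\Nrd^j$. Let $\kappa$ be the character of $\Q_{>0}^\times\backslash\widehat\Q^\times$ given on $\widehat\Z^\times$ by $z\mapsto z_\ell^{-1}\bmod\ell$. Multiplication by $(\kappa\circ\Nrd)^j$ is a bijection from $\Ac_M(W_2)$ to $\Ac_M(\theta_{j,j})$, and it transforms systems of eigenvalues by $\Theta:(t_p)\mapsto(p^jt_p)$. Thus \eqref{eq:JL} gives
\[[B_k(N)]\equiv\Theta\big([B_2(N)]+\mu(N/\ell)\,\mathcal E\big)\pmod2.\]
The right-hand side involves at most $|B_2(N)|+1$ systems.
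\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
With $C$ as in Lemma \ref{lem:short}, put
\[D=\frac{\log P}{5Ck\log(N_1\log N)}.\]
We may assume that $N$ is large and that $D\ge1$. Then $P\ge(N_1\log N)^{5Ck}$, so $P\ge5$ and $P\,\|\,N$. We apply Lemma \ref{lem:short} with $V=\log N\ge2D$. This is allowed because
\[X=(N_1V\log N)^C\le(N_1\log N)^{2C}\le N.\]
We obtain an admissible set $\Pc$ with $O_k(N^{1/3})$ exceptional forms.

Let $\{f,g\}$ be one of the pairs given by Lemma \ref{lem:pairs} with $\ell=P$, and suppose that both forms have degree at most $D$. Let $S$ be the union of their Galois orbits, and put $s=|S|\le2D$. We claim that the vectors $(a_h(p))_{p\in\Pc}$, for $h\in S$, are linearly dependent.

If not, there are $p_1,\dots,p_s\in\Pc$ with
\[\Delta=\det\big(a_h(p_i)\big)_{h\in S,\,i\le s}\ne0.\]
The Galois group permutes the rows, so $\Delta^2\in\Z$. The rows of $f$ and $g$ are congruent modulo $\mathfrak l$, so $P\mid\Delta^2$. Hadamard's inequality and Deligne's bound, together with $4s\le X$, now give
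\[P\le|\Delta|^2\le(4sX^{k-1})^s\le X^{2kD}\le(N_1\log N)^{4CkD}=P^{4/5}.\]
This contradiction proves the claim.

By Lemma \ref{lem:dependent}, $S$ contains an exceptional form. So $f$ or $g$ is conjugate to an exceptional form of degree at most $D$. As the pairs are disjoint, this happens for only $O_k(DN^{1/3})$ of them. Every other pair contains a form of degree greater than $D$. The number of such forms is therefore at least
\[\tfrac12\big(|B_k(N)|-|B_2(N)|-1\big)-O_k(N^{1/3}\log N).\]
By \eqref{eq:dim}, we have $|B_k(N)|=N^{1+o(1)}$ and $|B_2(N)|\sim|B_k(N)|/(k-1)$. The theorem follows with $c=1/(5C)$.
\end{proof}

\end{document}
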